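\documentclass[letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\jb}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title[A Liouville theorem for Benjamin-Ono coherent states]{A sharp Liouville theorem for coherent states of the Benjamin-Ono equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the bounded distributional solutions of the Benjamin-Ono equation
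$$\partial_t u-H\partial_x^2u=-\partial_x(u^2)$$
that are $o(|x-ct|^{-1/2})$ on one side of a line $x=ct$: every such solution is zero or a soliton. No decay is required on the other side, the solution need not lie in any Sobolev space, and $c$ is any real number. The rate is optimal, since the conclusion fails for $O(|x-ct|^{-1/2})$, even with decay on both sides. This improves a theorem of Stewart, who showed that two-sided decay of order $1+\epsilon$ implies decay of order $2$. More generally, we show that a bounded solution that carries mass at only finitely many asymptotic velocities is a multisoliton. The proof combines an estimate for the Lax flow that is local in the velocity with a removable singularity argument for spectral measures.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
This paper concerns real solutions of the Benjamin-Ono equation~\cite{Ben}
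\begin{equation}\label{eqn:BO}
\partial_tu-H\partial_x^2u=-\partial_x(u^2),
\end{equation}
in which the Hilbert transform $H$ has symbol $-i\sgn\xi$. Its solitons are the traveling waves $Q_c(x-x_0-ct)$, where
$$Q_c(x)=\frac{2c}{1+c^2x^2},\qquad c>0.$$
Stewart~\cite[Theorem 2]{St} proved that any solution which stays localized in a moving frame decays as fast as a soliton. More precisely, if $u\in L^\infty_tB^{1/2}_{2,1}$ and $\epsilon>0$, then
\begin{equation}\label{eqn:Stewart}
|u(x,t)|\lesssim\jb{x-t}^{-1-\epsilon}\quad\Longrightarrow\quad|u(x,t)|\lesssim\jb{x-t}^{-2}.
\end{equation}
He also pointed out that such solutions are expected to be solitons. The exponent $1$ in~\eqref{eqn:Stewart} is the one singled out by scaling. We show that the true threshold is $1/2$, and that half of the line can be ignored (see Theorems~\ref{thm:main} and~\ref{thm:sharp} for precise statements).

\begin{thm}[Main theorem, rough version]
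A bounded solution of~\eqref{eqn:BO} that decays faster than $|x-ct|^{-1/2}$ on one side of the line $x=ct$ is zero or a soliton. This fails at the rate $|x-ct|^{-1/2}$.
\end{thm}

Solitary waves were classified by Amick and Toland~\cite{AT}, and Kenig and Martel~\cite{KM} proved a Liouville theorem for localized solutions close to a soliton. Since~\cite{St} appeared, G\'erard's explicit formula~\cite{Ge} has led to a detailed description of large solutions in Sobolev spaces. Gassot, G\'erard and Miller~\cite{GGM} proved soliton resolution for regular, decaying data, and Gassot and G\'erard~\cite{GG} treated a class of infinite sums of solitons. Badreddine, Killip and Vi\c{s}an~\cite{BKV} showed that every $L^2$ solution converges locally, along each ray, to zero or to a soliton. Pan and Tian~\cite{PT1,PT2} obtained resolution theorems in $H^s$, $s>-1/2$, and related the asymptotic distribution of mass among velocities to the spectral measure of the Lax operator; see also~\cite{IST}. For solutions given by the $L^2$ flow, rigidity can be read off from these works. For instance, \cite{BKV} and orbital stability show that an $L^2$ solution satisfying the hypothesis in~\eqref{eqn:Stewart} is zero or a soliton.

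All of these results assume that $u(t)\in H^s(\R)$. The positive frequency part of $u$ is then a vector on which the Lax operator acts, and the potential is a relatively compact perturbation. Neither fact is available to us. A function that is $o(|x|^{-1/2})$ need not belong to any $H^s$, and a one-sided hypothesis leaves room for a step, a periodic wave train or a gas of solitons behind the front. The global existence of solutions with smooth bounded data of this kind was recently proved by Wang~\cite{Wa}. Our contribution is a rigidity theory for such non-decaying solutions, together with the exact decay threshold.

\subsection{Main results}
Let $\cT=\R$ or $\cT=[0,\infty)$. We call $u:\R\times\cT\to\R$ an \emph{admissible solution} if
\begin{equation}\label{eqn:growth}
\|u(t)\|_{L^\infty}\lesssim\jb{t}^{N}\quad\text{for some }N\geq 0
\end{equation}
and~\eqref{eqn:BO} holds in the sense of distributions. This makes sense because $H\partial_x^2\phi\in L^1$ for test functions $\phi$. By the equation, $u$ has a representative that is weak-$*$ continuous in time with values in $L^\infty$, and we always use it. Every bounded distributional solution is admissible. So is the solution with arbitrary $C_b^\infty$ data, by~\cite[Theorem 1.1]{Wa}.

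\begin{thm}\label{thm:main}
Let $c\in\R$, and let $u$ be an admissible solution on $\R\times\R$ such that
\begin{equation}\label{eqn:hypo}
\lim_{R\to+\infty}\ \sup_{t\in\R}\ \bigl\|x^{1/2}u(x+ct,t)\bigr\|_{L^\infty(x>R)}=0.
\end{equation}
Then either $u\equiv0$, or $c>0$ and $u(x,t)=Q_c(x-x_0-ct)$ for some $x_0\in\R$.
\end{thm}

By the symmetry $u(x,t)\mapsto u(-x,-t)$, one may assume decay on the left instead. Theorem~\ref{thm:main} contains~\eqref{eqn:Stewart}. It also gives the bounds $|\partial_x^mu|\lesssim\jb{x-t}^{-m-2}$ of~\cite[Theorem 3]{St}, with no hypothesis on the derivatives. The next result shows that its rate is optimal.

\begin{thm}\label{thm:sharp}
The solution $u\in L^\infty_tH^1$ with $u(x,0)=-2/(1+x^2)$ satisfies
$$|u(x,t)|\lesssim(1+|x|+|t|)^{-1/2}\qquad\text{on }\R^2.$$
\end{thm}

This solution is $O(\jb{x-ct}^{-1/2})$ for every $c$. It is not a soliton, so by Theorem~\ref{thm:main} it decays no faster. Thus the implication~\eqref{eqn:Stewart}, with $1+\epsilon$ replaced by $\alpha$, is true if and only if $\alpha>1/2$.

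We deduce Theorem~\ref{thm:main} from a classification that involves no frame at all. Call a velocity $v\in\R$ \emph{quiet} if, for some $\delta>0$,
\begin{equation}\label{eqn:quiet}
\liminf_{|t|\to\infty,\ t\in\cT}\ \int_{|x-vt|<\delta|t|}u(x,t)^2\,dx=0,
\end{equation}
and \emph{active} otherwise. Let $\Sigma(u)$ be the set of active velocities. It is closed, and it is unchanged by translations of $u$ in space and time. The sequence of times in~\eqref{eqn:quiet}, and its sign, may depend on $v$.

\begin{thm}\label{thm:general}
Let $u$ be an admissible solution on $\R\times\cT$.
\begin{enumerate}
\item[(i)] If $\Sigma(u)\cap(-\infty,0)$ is at most countable, then for each $t\in\cT$ there is a sequence of points $z_j(t)$ in the upper half-plane (empty, finite or infinite) such that
\begin{equation}\label{eqn:poles}
u(x,t)=\sum_j\frac{2\Im z_j(t)}{|x-z_j(t)|^2}.
\end{equation}
\item[(ii)] If $\Sigma(u)$ has $n<\infty$ elements, then $\Sigma(u)\subset(0,\infty)$, and $u$ is an $n$-soliton whose speeds are the elements of $\Sigma(u)$. For $n=0$ this means $u\equiv 0$.
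\end{enumerate}
\end{thm}

Here an $n$-soliton is the $H^1$ solution whose datum is a sum~\eqref{eqn:poles} with $n$ terms. When there is decay on both sides, a single sequence of times and an arbitrary trajectory suffice.

\begin{cor}\label{cor:traj}
Let $u$ be admissible on $\R\times[0,\infty)$. Suppose there are $t_n\to\infty$, $y_n\in\R$ and a function $h(r)=o(r^{-1/2})$, $r\to\infty$, such that $|u(x,t_n)|\leq h(|x-y_n|)$. Then $u$ is zero or a soliton.
\end{cor}

\subsection{Sketch of the proof}
Let $D=-i\partial_x$, and let $P^\pm$ be the projections to positive and negative frequencies. The Lax operator $L=D-P^+u(0)$ acts on the Hardy space $L^2_+$. The identity behind G\'erard's formula says that the unitary Lax flow $\Omega_t$ satisfies
$$x\,\Omega_t=\Omega_t(x-2tL).$$
A vector with spectral parameter $\lambda$ therefore travels with velocity $-2\lambda$. We cannot apply this to $P^+u$, as is done in the Sobolev theory. Instead we send localized test vectors $\psi$ into the regions where $u$ is small.

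When $u=0$, multiplying $\psi$ by $e^{i\eta x}$ translates its spectral measure by $\eta$. In general, the failure of this property is a distribution $\nu$ in the variable $\lambda$. It can be computed at large times from the imaginary part of
$$t\,k\bar f,\qquad f=\Omega_t\psi,\quad k=P^-(uf).$$
The function $k$ depends on $u$ everywhere, and it need not be negligible in a quiet cone. Our main estimate (Lemma~\ref{lem:key}) says that the integral of $|t|k\bar f$ over such a cone is nevertheless asymptotically real and nonnegative when $\lambda>0$.

Reality shows that $\nu$ vanishes at quiet values $\lambda>0$. Since $k\bar f$ has only negative frequencies, positivity gives a sign for the Cauchy transform of $\nu$ there. This sign is incompatible with a pole. Hence $\supp\nu$ has no isolated positive points, and a countable exceptional set is removable.

Once $\nu=0$ on $(0,\infty)$, the positive spectral subspace of $L$ must be $\theta L^2_+$, where $\theta=\exp(i\int_0^xu(y,0)\,dy)$ is the usual gauge factor. So $\theta$ is an inner function, which leads to~\eqref{eqn:poles}. A commutator argument bounds its degree by the number of active velocities. Inner functions were used to recognize multisolitons from spectral data by Sun~\cite{Sun}, and for infinite sums in $L^2$ by Pan and Tian~\cite{PT1}.

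\subsection{Plan of the paper}
\begin{itemize}
\item Section~\ref{sec:prelim} fixes notation and collects facts about inner functions and cutoffs.
\item Section~\ref{sec:flow} constructs the Lax flow of an admissible solution.
\item Section~\ref{sec:cone} contains the estimates in a quiet cone.
\item Section~\ref{sec:proofs} proves Theorem~\ref{thm:general}, then Theorem~\ref{thm:main} and Corollary~\ref{cor:traj}, and finally Theorem~\ref{thm:sharp}.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Definitions}
We write $\jb{f,g}=\int f\bar g$ and $\|f\|=\|f\|_{L^2}$. Let
$$P^\pm=\mathbf 1_{\pm D>0},\qquad \Pi_\sigma=\mathbf 1_{D>\sigma},\qquad L^2_\pm=P^\pm L^2,\qquad H^s_+=P^+H^s.$$
Then $H\partial_x=|D|$ and $1-iH=2P^-$. For $\eta\geq0$, the operator $S_\eta f=e^{i\eta x}f$ is an isometry of $L^2_+$. Set
$$\cD=\{\psi\in H^1_+:x\psi\in L^2\},\qquad\cD_0=\{\psi:\hat\psi\in C_c^\infty(0,\infty)\}.$$
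Both spaces are dense in $H^1_+$ and invariant under $S_\eta$. If $\psi\in\cD$, then $x\psi=\lim_{\eta\downarrow0}(i\eta)^{-1}(S_\eta-1)\psi$ belongs to $L^2_+$.

For real $v\in L^\infty$, let $T_vf=P^+(vf)$. The Lax operator $L_v=D-T_v$ is self-adjoint on $L^2_+$ with domain $H^1_+$, and it is bounded below. It determines $v$, because $S_\eta^{-1}T_vS_\eta f\to vf$ as $\eta\to\infty$.

\subsection{Inner functions}
We use the following standard facts about inner functions on the upper half-plane~\cite{Ga}. A unimodular function $\theta$ is inner if and only if $\theta L^2_+\subset L^2_+$. An inner function that is continuous on $\R$ is the product of $e^{iax}$, $a\geq0$, and a Blaschke product whose zeros $z_j$ have no finite accumulation point. In that case
\begin{equation}\label{eqn:inner}
-i\frac{\theta'(x)}{\theta(x)}=a+\sum_j\frac{2\Im z_j}{|x-z_j|^2}.
\end{equation}
Finally, $L^2_+\ominus\theta L^2_+$ has finite dimension $m$ if and only if $\theta$ is a Blaschke product of degree $m$.

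\begin{lemma}\label{lem:shift}
\textup{(a)} Let $V$ be an isometry of $L^2_+$ with $xV\phi=V(x\phi)$ for all $\phi\in\cD_0$. Then $V$ is multiplication by an inner function, which is constant if $V$ is onto.

\textup{(b)} If $f\in H^1_+$ and $L_vS_\eta f=S_\eta(L_v+\eta)f$ for all $\eta>0$, then $L_vf=(D-v)f$.
\end{lemma}
\begin{proof}
(a) For $\phi\in\cD_0$, the function $e^{-i\eta x}VS_\eta\phi$ has zero derivative in $\eta$. So $V$ commutes with every $S_\eta$, and hence with the unilateral shift $\frac{x-i}{x+i}=1-2\int_0^\infty e^{-\eta}S_\eta\,d\eta$. The commutant of the shift consists of the $H^\infty$ multipliers, and the claim follows.

(b) Since $L_vS_\eta f=P^+S_\eta(D-v+\eta)f$, the hypothesis says that $P^+S_\eta P^-(vf)=0$ for all $\eta>0$. Thus $P^-(vf)=0$.
\end{proof}

\subsection{Bounds involving slowly varying cutoffs}
For $|t|\geq1$ we use the variable
$$\lambda=\lambda(x)=-\frac{x}{2t}.$$
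Let $I$ be a bounded open interval, let $\chi_0\in C_c^\infty(I)$ be real, and put $\chi(x)=\chi_0(\lambda(x))$. Thus $\chi$ is supported in $-2tI$.

\begin{lemma}\label{lem:cutoff}
The following bounds hold uniformly for $|t|\geq1$, for every $M$.

\textup{(a)} If $q'\in C_c^\infty(\R)$, then $[\chi,q(D)]$ has norm $O(|t|^{-1})$ from $L^2$ to $L^2$ and from $L^1$ to $L^2$. If $h=0$ on $-2tI$, then $\|[\chi,q(D)]h\|\lesssim_M|t|^{-M}\|h\|$.

\textup{(b)} If $h\in L^1$ and $\supp\hat h\subset(-\infty,-\delta]$ with $\delta>0$, then $|\int\chi^2h|\lesssim_{M,\delta}|t|^{-M}\|h\|_{L^1}$.
\end{lemma}
\begin{proof}
The commutator has kernel $\frac{\chi(x)-\chi(y)}{x-y}\kappa(x-y)$, where $\kappa$ is a Schwartz function. The kernel is therefore $O(|t|^{-1}|\kappa(x-y)|)$. For $y\notin-2tI$ it vanishes unless $|x-y|\gtrsim|t|$. This gives (a). Part (b) follows from Parseval's identity, since $\widehat{\chi^2}(\xi)=2|t|\widehat{\chi_0^2}(-2t\xi)$.
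\end{proof}

\section{The Lax flow}\label{sec:flow}

From now on $u$ is admissible, and $L_t=L_{u(t)}$. For solutions in Sobolev spaces, the next proposition is the operator form of G\'erard's formula~\cite{Ge}; see~\cite{KLV,GGM,BKV}. We use the same Lax pair as~\cite{Wu,KLV,BKV}. Since our solutions are only distributional and do not decay, we give a full proof.

\begin{prop}\label{prop:flow}
There is a unitary propagator $\Omega_{t,s}$, $s,t\in\cT$, on $L^2_+$ that preserves $H^1_+$ and $\cD$ and satisfies
\begin{align}
L_t\Omega_{t,s}\psi&=\Omega_{t,s}L_s\psi,&&\psi\in H^1_+,\label{eqn:iso}\\
x\,\Omega_{t,s}\psi&=\Omega_{t,s}\bigl(x-2(t-s)L_s\bigr)\psi,&&\psi\in\cD.\label{eqn:ballistic}
\end{align}
\end{prop}
\begin{proof}
We work on a compact time interval, where $u$ is bounded. For real $v\in L^\infty$ define the skew-Hermitian form
$$\fp_v(f,\phi)=i\jb{Df,D\phi}-2i\int_0^\infty\jb{v\Pi_\sigma f,\Pi_\sigma\phi}\,d\sigma.$$
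It is bounded on $H^1_+$, because $\int_0^\infty\|\Pi_\sigma f\|^2d\sigma=\jb{Df,f}$. We will solve
\begin{equation}\label{eqn:flow}
f\in L^\infty_tH^1_+,\qquad\frac{d}{dt}\jb{f,\phi}=\fp_{u(t)}(f,\phi)\quad\text{for all }\phi\in H^1_+.
\end{equation}
Any solution has $\partial_tf\in L_t^\infty H_+^{-1}$. It is therefore continuous in $L^2_+$, and the product rule applies to the pairing of two solutions. By skew symmetry this pairing is constant. In particular, solutions are unique and conserve the $L^2$ norm.

\emph{Step 1: an approximate Lax equation.} For real $v\in C_b^\infty$, put $B_v=i(T_{|D|v}-T_v^2)$. On $H^2_+$ we have
\begin{equation}\label{eqn:algebra}
[B_v,L_v]=-T_{\partial_x(|D|v-v^2)},\qquad\jb{(iL_v^2+B_v)f,\phi}=\fp_v(f,\phi).
\end{equation}
For $v\in C_c^\infty$, the first formula is the Lax identity (see~\cite{Ge}), and the second follows from $\xi+\xi'-|\xi-\xi'|=2\min(\xi,\xi')$. For general $v$, cut $v$ off at scale $R\to\infty$. Then $v$, $|D|v$ and their derivatives are approximated boundedly and pointwise, so both formulas pass to the limit.

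Let a superscript $\epsilon$ denote mollification in $(x,t)$, with a kernel that samples only later times. Put $v=u^\epsilon$ and $r=(u^2)^\epsilon-v^2$. Then
$$\partial_tv=\partial_x(|D|v-v^2-r).$$
As $\epsilon\to0$, we have $v\to u$ and $r\to0$ boundedly and almost everywhere. Also $v(t)\to u(t)$ weak-$*$ for every $t$. Since $T_{\partial_xr}=-i[T_r,D]=-i[T_r,L_v]-i[T_r,T_v]$, formula~\eqref{eqn:algebra} gives
$$\partial_tL_v=[B_v-iT_r,L_v]+\mathcal E^\epsilon,\qquad\mathcal E^\epsilon=-i[T_r,T_v].$$
The operators $\mathcal E^\epsilon(t)$ are uniformly bounded, and they tend strongly to $0$ for almost every $t$.

\emph{Step 2: passage to the limit.} The operators $iL_v^2+B_v-iT_r$ are skew-adjoint with domain $H^2_+$ and depend smoothly on $t$. By Kato's theorem~\cite[Section X.12]{RS}, they generate a unitary propagator $\Omega^\epsilon_{t,s}$ that preserves $H^2_+$. Step 1 yields
\begin{equation}\label{eqn:approx}
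\jb{\Omega^\epsilon_{t,s}\psi,L_{v(t)}\phi}-\jb{L_{v(s)}\psi,\Omega^\epsilon_{s,t}\phi}=\int_s^t\jb{\mathcal E^\epsilon(\tau)\Omega^\epsilon_{\tau,s}\psi,\Omega^\epsilon_{\tau,t}\phi}\,d\tau
\end{equation}
for $\psi,\phi\in H^2_+$, and by density for $\psi,\phi\in H^1_+$. It follows that $\Omega^\epsilon_{t,s}$ is bounded on $H^1_+$, uniformly in $\epsilon$.

Thus, for $\psi\in H^1_+$, the functions $f^\epsilon(t)=\Omega^\epsilon_{t,s}\psi$ are bounded in $H^1_+$ and uniformly Lipschitz in $H^{-1}_+$. Along a subsequence they converge weakly in $H^1_+$ at each time. The limit solves~\eqref{eqn:flow}, because $v\Pi_\sigma\phi\to u\Pi_\sigma\phi$ in $L^2_{x,t,\sigma}$ and $r\phi\to0$ in $L^2_{x,t}$. The limit is unique and has norm $\|\psi\|$, so the whole family converges strongly in $L^2$. This defines a unitary propagator $\Omega_{t,s}$ preserving $H^1_+$, which is the strong limit of $\Omega^\epsilon_{t,s}$. Since $L_{v(t)}\phi\rightharpoonup L_t\phi$ for every $t$, letting $\epsilon\to0$ in~\eqref{eqn:approx} gives~\eqref{eqn:iso}.

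\emph{Step 3: the position operator.} Let $f(t)=\Omega_{t,s}\psi$ with $\psi\in\cD$, and let $\phi(t)$ be another solution of~\eqref{eqn:flow}. For $\sigma>0$ we have $\Pi_{\sigma+\eta}S_\eta f=e^{i\eta x}\Pi_\sigma f$ and $\Pi_{\sigma+\eta}\phi=e^{i\eta x}\Pi_\sigma S_\eta^*\phi$. Therefore
$$\frac{d}{dt}\jb{S_\eta f,\phi}=\fp_u(f,S_\eta^*\phi)-\fp_u(S_\eta f,\phi)=-i\eta\jb{G_\eta,\phi},$$
where
$$G_\eta=S_\eta(2D+\eta)f-\frac2\eta\int_0^\eta\Pi_\sigma(uS_\eta f)\,d\sigma.$$
Consequently
$$\frac{S_\eta-1}{i\eta}f(t)=\Omega_{t,s}\frac{S_\eta-1}{i\eta}\psi-\int_s^t\Omega_{t,\tau}G_\eta(\tau)\,d\tau.$$
As $\eta\downarrow0$, $G_\eta(\tau)\to2L_\tau f(\tau)$ boundedly in $L^2$. By~\eqref{eqn:iso}, the right side converges in $L^2$ to the right side of~\eqref{eqn:ballistic}. The left side converges pointwise to $xf(t)$.
\end{proof}

We abbreviate $\Omega_t=\Omega_{t,0}$ and $L=L_{u(0)}$, and we let $E$ be the projection-valued spectral measure of $L$. We need two consequences of the proposition. The second identifies $-2L$ as the asymptotic velocity; compare~\cite{PT1,PT2} in the Sobolev setting.

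\begin{cor}\label{cor:flow}
\textup{(a)} An admissible solution is determined by $u(0)$.

\textup{(b)} For $b\in C_0(\R)$ and $\psi\in L^2_+$, we have $\|b(\lambda)\Omega_t\psi-\Omega_tb(L)\psi\|\to0$ as $|t|\to\infty$.
\end{cor}
\begin{proof}
(a) Let $\tilde u$ have the same datum, and let $\tilde\Omega_t$ be its flow. By Proposition~\ref{prop:flow}, the unitary operator $V=\tilde\Omega_t\Omega_{0,t}$ commutes with $x$ on $\cD$. By Lemma~\ref{lem:shift}(a) it is a constant. Hence $L_{\tilde u(t)}=VL_{u(t)}V^*=L_{u(t)}$.

(b) For $\phi\in\cD$, \eqref{eqn:ballistic} gives $(\lambda\pm i)\Omega_t\phi=\Omega_t(L\pm i)\phi+O(|t|^{-1})$ in $L^2$. Since $(L\pm i)\cD$ is dense, the claim holds for $b=(\cdot\pm i)^{-1}$. The functions $b$ for which it holds form a closed algebra, so the Stone-Weierstrass theorem applies.
\end{proof}

\section{Estimates in a quiet cone}\label{sec:cone}

Let $|t|\geq1$, let $\psi\in\cD$ with $\|\jb{x}\psi\|\leq1$, and write $u=u(t)$. Define
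\begin{equation}\label{eqn:fgk}
f=\Omega_t\psi,\qquad g=\Omega_t(x\psi),\qquad k=P^-(uf).
\end{equation}
Then $\|f\|,\|g\|\leq1$ and $\|k\|\leq\|uf\|\lesssim|t|^N$. Proposition~\ref{prop:flow} says that $(x+2tL_t)f=g$, that is,
\begin{equation}\label{eqn:k}
k=uf+(\lambda-D)f+\frac{g}{2t}.
\end{equation}
Since $u$ is real, it drops out of the imaginary part of $k\bar f$:
\begin{equation}\label{eqn:im}
\Im(k\bar f)=\frac12\partial_x|f|^2+\frac1{2t}\Im(g\bar f).
\end{equation}
The imaginary part determines the real part. Indeed, if $A\in C_c^\infty$ is real, then $(A-iHA)k\in L^2_-$ is orthogonal to $f$. Take $A=a(\lambda)$ with $a\in C_c^\infty$ real, so that $HA=-\sgn(t)(Ha)(\lambda)$. The real part of the orthogonality relation is
\begin{equation}\label{eqn:re}
\int a(\lambda)\Re(k\bar f)\,dx=\sgn(t)\int(Ha)(\lambda)\Im(k\bar f)\,dx.
\end{equation}
The functions $a$, $Ha$ and their derivatives are bounded. So~\eqref{eqn:im}, \eqref{eqn:re} and an integration by parts give
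\begin{equation}\label{eqn:apriori}
\Bigl|\int a(\lambda)\,k\bar f\,dx\Bigr|\lesssim_a|t|^{-1},
\end{equation}
whatever the size of $u$.

\begin{lemma}\label{lem:key}
Let $I$, $\chi_0$, $\chi$ be as in Lemma~\ref{lem:cutoff}, and put $\varepsilon=\|u(t)\|_{L^2(-2tI)}$. There is $\varepsilon_0>0$ such that the following hold when $\varepsilon\leq\varepsilon_0$. Neither $\varepsilon_0$ nor the implicit constants depend on $t$ or $\psi$.

\textup{(a)} If $I\subset(-\infty,0)$, then $\|\chi f\|\lesssim|t|^{-1/2}$.

\textup{(b)} If $I\subset(0,\infty)$, then
$$\dist\Bigl(|t|\int\chi^2k\bar f\,dx,\ [0,\infty)\Bigr)\lesssim\varepsilon+|t|^{-1/2}.$$
\end{lemma}
\begin{proof}
Put $F=\chi f\in H^1$. We may assume $\varepsilon\leq1$.

(a) Multiply~\eqref{eqn:k} by $\chi^2\bar f$, integrate, and take real parts. By~\eqref{eqn:apriori},
$$\jb{DF,F}-\int\lambda|F|^2=\int u|F|^2+O(|t|^{-1}).$$
Since $f$ has only positive frequencies, $\||D|^{1/2}P^-F\|\lesssim\||\xi|^{1/2}\hat\chi\|_{L^1}\lesssim|t|^{-1/2}$. Also $-\lambda\gtrsim1$ on $\supp\chi$. Hence $\|F\|_{H^{1/2}}^2\lesssim\varepsilon\|F\|_{L^4}^2+|t|^{-1}$, and Sobolev embedding gives the claim.

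(b) \emph{Step 1: low frequencies.} Choose $\delta>0$ with $\supp\chi_0\subset[4\delta,\infty)$. Let $p$ be a smooth function equal to $1$ on $(-\infty,\delta]$ and to $0$ on $[2\delta,\infty)$. Set
$$\ell=p(D)f,\qquad w=k\,\overline{(f-\ell)}.$$
Then $\|w\|_{L^1}\lesssim|t|^N$ and $\supp\hat w\subset(-\infty,-\delta]$. Choose a real $m\in C_c^\infty$ with $m(\xi)=\xi$ on $[0,2\delta]$ and $|m|\leq3\delta$, so that $D\ell=m(D)\ell$.

Apply $\chi p(D)$ to~\eqref{eqn:k}. We have $p(D)k=k$, and $[p(D),\lambda]$ has norm $O(|t|^{-1})$. Thus
\begin{equation}\label{eqn:low}
\chi k=(\lambda-m(D))(\chi\ell)+R,
\end{equation}
where
$$R=p(D)(uF)+[\chi,p(D)](uf)-[\chi,m(D)]\ell+O_{L^2}(|t|^{-1}).$$
The function $uf$ has $L^1$ norm at most $\varepsilon$ on $-2tI$, and $L^2$ norm $O(|t|^N)$ elsewhere. Lemma~\ref{lem:cutoff}(a) therefore gives
\begin{equation}\label{eqn:R}
\|R\|\lesssim\varepsilon\|F\|_{L^\infty}+|t|^{-1}.
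\end{equation}
By Lemma~\ref{lem:cutoff}(b), $\int\chi^2w=O(t^{-2})$. Since $k\bar f=k\bar\ell+w$, we obtain
\begin{equation}\label{eqn:positive}
\int\chi^2k\bar f=\jb{(\lambda-m(D))(\chi\ell),\chi\ell}+\jb{R,\chi\ell}+O(t^{-2}).
\end{equation}
The first term on the right is real, and it is at least $\delta\|\chi\ell\|^2$. Combining this with~\eqref{eqn:apriori} and~\eqref{eqn:R}, and then using~\eqref{eqn:low}, we find
\begin{equation}\label{eqn:Y}
\|\chi\ell\|+\|\chi k\|\lesssim Y:=|t|^{-1/2}+\varepsilon\|F\|_{L^\infty}.
\end{equation}

\emph{Step 2: a pointwise bound.} This is an argument of Klainerman-Sobolev type; compare~\cite{IT}. By~\eqref{eqn:im}, for every $x_0$,
$$\frac12|F(x_0)|^2=\Im\int_{-\infty}^{x_0}\chi^2k\bar\ell+\Im\int_{-\infty}^{x_0}\chi^2w+O(|t|^{-1}).$$
The first integral is $O(Y^2)$. For the second, take a Schwartz function $\rho$ with $\int\rho=1$ and Fourier support in $[-\delta/2,\delta/2]$. Write
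$$\mathbf 1_{x>0}=G_1+G_2,\qquad G_1(x)=\int_{-\infty}^x\rho,\qquad G_2\in L^2\cap L^\infty.$$
The function $G_1(x_0-\cdot)w$ has Fourier support in $(-\infty,-\delta/2]$, so its contribution is $O(t^{-2})$ by Lemma~\ref{lem:cutoff}(b). Since $\chi^2w=\chi k\,\overline{(F-\chi\ell)}$, the contribution of $G_2$ is at most
$$\|\chi k\|\bigl(\|G_2\|\,\|F\|_{L^\infty}+\|G_2\|_{L^\infty}\|\chi\ell\|\bigr).$$
Altogether $\|F\|_{L^\infty}^2\lesssim Y^2+Y\|F\|_{L^\infty}$, so $\|F\|_{L^\infty}\lesssim Y$. For $\varepsilon_0$ small, this gives $\|F\|_{L^\infty}\lesssim|t|^{-1/2}$.

Now~\eqref{eqn:R} and~\eqref{eqn:Y} show that $|\jb{R,\chi\ell}|\lesssim(\varepsilon+|t|^{-1/2})|t|^{-1}$. The claim follows from~\eqref{eqn:positive}.
\end{proof}

Call a bounded open interval $I$ \emph{quiet} if $\|u(t_n)\|_{L^2(-2t_nI)}\to0$ for some sequence $|t_n|\to\infty$. A velocity $v$ is quiet exactly when $-v/2$ lies in a quiet interval.

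\begin{cor}\label{cor:spec}
If some velocity is quiet, then
$$[0,\infty)\subset\sigma(L)\subset[0,\infty)\cup\{-v/2:v\in\Sigma(u)\}.$$
\end{cor}
\begin{proof}
If $I\subset(-\infty,0)$ is quiet, then Lemma~\ref{lem:key}(a) and Corollary~\ref{cor:flow}(b) give $\chi_0(L)=0$ for every real $\chi_0\in C_c^\infty(I)$. This proves the second inclusion.

For the first, let $v$ be quiet along the times $t_n$. Take $\phi\in\cD_0$ with $\|\phi\|=1$, and put $\phi_n=\phi(\cdot-vt_n)$. By~\eqref{eqn:growth}, \eqref{eqn:quiet} and the rapid decay of $\phi$, we have $\|u(t_n)\phi_n\|\to0$. Since $L_{t_n}$ is unitarily equivalent to $L$, it follows that $\dist(\xi,\sigma(L))\leq\|(D-\xi)\phi\|$. For $\xi\geq0$ the right side can be made arbitrarily small.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{Removing the exceptional velocities}

\begin{prop}\label{prop:transport}
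If $\Sigma(u)\cap(-\infty,0)$ is at most countable, then
\begin{equation}\label{eqn:transport}
E(\Delta+\eta)S_\eta=S_\eta E(\Delta)
\end{equation}
for all $\eta>0$ and all Borel sets $\Delta\subset(0,\infty)$.
\end{prop}
\begin{proof}
Let $U$ be the union of the quiet intervals in $(0,\infty)$. By hypothesis, $(0,\infty)\setminus U$ is at most countable.

Fix $\psi\in\cD$ with $\|\jb x\psi\|\leq1$, and let $\mu_\eta(\Delta)=\|E(\Delta)S_\eta\psi\|^2$. Given $\omega\in C_c^\infty(0,\infty)$ with $\omega\geq0$, define the finite measures
$$\mu^0=\int\omega(\eta)\mu_\eta\,d\eta\geq0,\qquad\mu^1=\int\omega'(\eta)\mu_\eta\,d\eta.$$
Let $\nu=\partial_\lambda\mu^0-\mu^1$. This real distribution has order at most one, and it acts on all functions $b$ with $b,b'\in C_0(\R)$ by $\nu(b)=-\int b'\,d\mu^0-\int b\,d\mu^1$.

\emph{Step 1: $\nu$ on the quiet set.} Define $f_\eta,g_\eta,k_\eta$ by~\eqref{eqn:fgk}, with $S_\eta\psi$ in place of $\psi$. Then $\partial_\eta f_\eta=ig_\eta$, so~\eqref{eqn:im} becomes
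$$(\partial_\eta-2t\partial_x)|f_\eta|^2=-4t\Im(k_\eta\bar f_\eta).$$
Integrate this against $\omega(\eta)b(\lambda(x))$ and use Corollary~\ref{cor:flow}(b). The result is
\begin{equation}\label{eqn:nu}
\nu(b)=-\lim_{|t|\to\infty}4t\iint\omega(\eta)\,b(\lambda)\Im(k_\eta\bar f_\eta)\,dx\,d\eta.
\end{equation}
Let $a=\chi_0^2$, with $\chi_0$ real and supported in a quiet interval $I\subset(0,\infty)$. We evaluate the limit along the times associated with $I$. Lemma~\ref{lem:key}(b) applies uniformly in $\eta$. Taking $b=a$ in~\eqref{eqn:nu}, and then taking $b=Ha$ and using~\eqref{eqn:re}, we get
\begin{equation}\label{eqn:signs}
\nu(a)=0,\qquad\nu(Ha)=-\lim_{n\to\infty}4|t_n|\iint\omega\,\chi^2\Re(k_\eta\bar f_\eta)\,dx\,d\eta\leq0.
\end{equation}
By polarization in $\chi_0$, the first relation shows that $\nu=0$ on $U$.

\emph{Step 2: isolated points are removable.} Consider the Cauchy transform
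$$\Gamma(z)=\nu\Bigl(\frac1{\cdot-z}\Bigr)=\int\frac{d\mu^0(\lambda)}{(\lambda-z)^2}-\int\frac{d\mu^1(\lambda)}{\lambda-z},\qquad z\notin\R.$$
It extends holomorphically to $\C\setminus\supp\nu$, and it is real on $\R\setminus\supp\nu$. For $a$ as above, $Ha(\lambda)=\frac1\pi\int\frac{a(y)}{\lambda-y}\,dy$ is an ordinary integral for $\lambda$ near $\supp\nu$. Hence $\nu(Ha)=\frac1\pi\int a\,\Gamma$, and~\eqref{eqn:signs} gives
\begin{equation}\label{eqn:Gamma}
\Gamma\leq0\quad\text{on }U.
\end{equation}

Suppose that $\lambda_0>0$ is an isolated point of $\supp\nu$. Near $\lambda_0$ we have $\nu=\alpha\delta_{\lambda_0}'+\beta\delta_{\lambda_0}$ with real $(\alpha,\beta)\neq(0,0)$. Thus
$$\Gamma(z)=\frac{\alpha}{(\lambda_0-z)^2}+\frac\beta{\lambda_0-z}+O(1).$$
Multiply by $(\lambda_0-z)^2$ and let $z\to\lambda_0$ vertically. Dominated convergence shows that $\alpha=\mu^0(\{\lambda_0\})\geq0$. The set $U$ accumulates at $\lambda_0$ from both sides, so~\eqref{eqn:Gamma} forces first $\alpha=0$ and then $\beta=0$. This is a contradiction.

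Therefore $\supp\nu\cap(0,\infty)$ is at most countable, is closed in $(0,\infty)$, and has no isolated points. By Baire's theorem it is empty.

\emph{Step 3: conclusion.} Since $\omega$ was arbitrary, $(\partial_\eta+\partial_\lambda)\mu_\eta=0$ in the sense of distributions on $(0,\infty)^2$. The map $\eta\mapsto\mu_\eta$ is weakly continuous on $[0,\infty)$, so $\mu_\eta(\Delta+\eta)=\mu_0(\Delta)$ for $\Delta\subset(0,\infty)$. By density,
$$\|E(\Delta+\eta)S_\eta\psi\|=\|E(\Delta)\psi\|\qquad\text{for all }\psi\in L^2_+.$$
Applying this to the range and to the kernel of $E(\Delta)$, and recalling that $S_\eta$ is an isometry, we obtain~\eqref{eqn:transport}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}(i)}
By time translation it suffices to treat $t=0$. Put
$$u_0=u(0),\qquad\theta(x)=\exp\Bigl(i\int_0^xu_0\Bigr),\qquad\cH=\Ran E((0,\infty)).$$
On $L^2(\R)$ we have $D-u_0=\theta D\bar\theta$.

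If $\psi\in\cH$ has bounded spectral support, then~\eqref{eqn:transport} gives $LS_\eta\psi=S_\eta(L+\eta)\psi$. By Lemma~\ref{lem:shift}(b), $L\psi=\theta D\bar\theta\psi$. It follows that $e^{isL}=\theta e^{isD}\bar\theta$ on $\cH$ for all real $s$. So $\bar\theta\cH$ is a closed translation invariant subspace of $L^2$, and it consists of all functions whose Fourier transform vanishes outside some measurable set $A$.

By~\eqref{eqn:transport}, $\cH$ is also invariant under $S_\eta$. Hence $A+\eta\subset A$ up to null sets for all $\eta>0$, and $A=(\xi_0,\infty)$ for some $\xi_0\in[-\infty,\infty]$. The spectrum of $L$ on $\cH$ is the closure of $A$, so Corollary~\ref{cor:spec} gives $\xi_0=0$. We have shown that
\begin{equation}\label{eqn:H}
\cH=\theta L^2_+.
\end{equation}
In particular $\theta$ is inner, and $u_0=-i\theta'/\theta$ has the form~\eqref{eqn:inner}.

It remains to show that $a=0$. Write $\theta=e^{iax}\theta_1$ with $\theta_1$ inner. For $\phi\in\cD_0$ we have $\theta_1\phi\in\cD$ and $L(\theta_1\phi)=\theta_1(D-a)\phi$. Fix $t$, and consider the isometry
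$$V\phi=\Omega_t\bigl(\theta_1e^{-it(D-a)^2}\phi\bigr).$$
Proposition~\ref{prop:flow} gives $xV\phi=V(x\phi)$ and $L_tV\phi=V(D-a)\phi$ for $\phi\in\cD_0$. By Lemma~\ref{lem:shift}(a), $V$ is multiplication by an inner function $\vartheta$. This function lies in $H^1_{\mathrm{loc}}$, because $V\cD_0\subset H^1$. Lemma~\ref{lem:shift}(b) applies to $\vartheta\phi$ and gives
$$(D-u(t))(\vartheta\phi)=\vartheta(D-a)\phi.$$
Hence $u(t)=a-i\vartheta'/\vartheta\geq a$, by~\eqref{eqn:inner}. This holds for every $t$, and some velocity is quiet, so $a=0$.\qed

\subsection{Proof of Theorem~\ref{thm:general}(ii)}
By~\eqref{eqn:H},
$$K:=L^2_+\ominus\theta L^2_+=\Ran E((-\infty,0])\subset H^1_+.$$
If $0\neq\psi\in K$, then $\bar\theta\psi\in L^2_-$, so $\jb{L\psi,\psi}=\jb{D(\bar\theta\psi),\bar\theta\psi}<0$. Thus $0$ is not an eigenvalue of $L$. By Corollary~\ref{cor:spec}, $K$ is the sum of at most $n$ eigenspaces of $L$. We claim that $\dim K\leq n$. This is clear if $n=0$, so suppose that $\dim K>n\geq1$.

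Let $K_1=\{\varphi\in K:x\varphi\in K\}$. If $\psi\in K$ and its holomorphic extension vanishes at $i$, then $\varphi=\psi/(x-i)$ belongs to $L^2_+$ and is orthogonal to $\theta L^2_+$. Since $x\varphi=\psi+i\varphi$, we have $\varphi\in K_1$. Therefore $\dim K_1\geq n$.

Next, suppose that $\varphi\in K_1$ and $\int u_0\varphi=0$. The Fourier transform of $u_0\varphi$ lies in $H^1$ and vanishes at the origin, so $xP^+(u_0\varphi)=P^+(xu_0\varphi)$. Hence $xL\varphi=L(x\varphi)+i\varphi\in K$, which means that $L\varphi\in K_1$.

Imposing in turn the $n-1$ linear conditions $\int u_0L^j\varphi=0$, $0\leq j\leq n-2$, we find $\varphi\neq0$ such that $\varphi,L\varphi,\dots,L^{n-1}\varphi\in K_1$. On $K$, each eigenprojection is a polynomial in $L$ of degree at most $n-1$. So $K_1$ contains an eigenfunction $\phi\neq0$. Then $\jb{L\phi,x\phi}$ is real. On the other hand, $x\phi\in L^2_+$, so
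$$\Im\jb{L\phi,x\phi}=\Im\jb{(D-u_0)\phi,x\phi}=\tfrac12\|\phi\|^2.$$
This contradiction proves the claim.

Thus $\theta$ is a Blaschke product of some degree $m\leq n$, and $u_0$ is a sum~\eqref{eqn:poles} with $m$ terms. The $m$-soliton with this datum is bounded, so it equals $u$ by Corollary~\ref{cor:flow}(a). It is known (see~\cite{Sun} or~\cite[Theorem 1.1 and Corollary 2.2]{GGM}) that for an $m$-soliton there are distinct speeds $c_1,\dots,c_m>0$ and points $x_j$ such that
$$\Bigl\|u(t)-\sum_{j=1}^mQ_{c_j}(\cdot-x_j-c_jt)\Bigr\|_{H^1}\to0\qquad\text{as }t\to\pm\infty.$$
For $m\leq1$ this is immediate. Hence $\Sigma(u)=\{c_1,\dots,c_m\}$ and $m=n$.\qed

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:traj}}
Assume~\eqref{eqn:hypo}. Let $v\neq c$ and $\delta=|v-c|/2$, and let $|t|\to\infty$ with $t$ of the same sign as $v-c$. On the interval $|x-vt|<\delta|t|$ we have $x-ct\geq\delta|t|$, so $u^2=o(|t|^{-1})$ there. Thus $v$ is quiet, and $\Sigma(u)\subset\{c\}$. Theorem~\ref{thm:main} now follows from Theorem~\ref{thm:general}(ii).

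For the corollary, pass to a subsequence along which $y_n/t_n\to c\in[-\infty,\infty]$. The same computation at the times $t_n$ shows that every real $v\neq c$ is quiet. So $\Sigma(u)$ has at most one element.\qed

\subsection{Proof of Theorem~\ref{thm:sharp}}
This solution was studied by Blackstone, Gassot, G\'erard and Miller~\cite{BGGM}, who represented it explicitly and proved that it scatters. We need a pointwise bound that is uniform on $\R^2$, so we verify a convenient formula directly. For $\Im z>-1$, set
$$J(z,t)=\int_0^\infty e^{it\xi^2+iz\xi-\xi}\,d\xi,\qquad Z(z,t)=\int_0^\infty\frac{e^{it\xi^2+iz\xi-\xi}}{1-it\xi}\,d\xi.$$
We will show that $u=-2\Im(Z_x/Z)$.

\subsubsection{The formula}
Write $|J|^2$ as a double integral, and integrate along the lines on which the difference of the two frequencies is constant. This gives the first of the identities
\begin{equation}\label{eqn:ZJ}
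\Re Z=|J|^2,\qquad Z-tZ_x=J,\qquad Z(x,t)=\int_0^\infty e^{-s}J(x+ts,t)\,ds
\end{equation}
for real $x$. The other two are immediate.

Since $Z$ is bounded in the upper half-plane, \eqref{eqn:ZJ} shows that $\Re Z>0$ there. For $t\neq0$, a real zero of $Z$ would be a multiple zero by~\eqref{eqn:ZJ}, which is incompatible with $\Re Z>0$ above the axis. For $t=0$ we have $Z=(1-iz)^{-1}$. So $Z$ has no zeros in $\Im z\geq0$. For fixed $t$, integration by parts gives $Z=i/z+O(z^{-2})$, $Z_z=O(z^{-2})$ and $Z_{zz}=O(z^{-3})$ in this region. Therefore $iZ_x/Z\in H^1_+$.

Put $\Phi=i\log(Z/\bar Z)$ and $u=\Phi_x=-2\Im(Z_x/Z)$. Then $u(x,0)=-2/(1+x^2)$ and $P^+u=iZ_x/Z$, so $|D|u=\partial_x^2\log|Z|^2$. This gives
$$|Z|^2\bigl(\Phi_t-|D|u+u^2\bigr)=2\Re\bigl[(iZ_t-Z_{xx})\bar Z\bigr]+2|Z_x|^2.$$
Let $p=1-it\xi$, $q=1+it\eta$ and $\Psi=ix(\xi-\eta)+it(\xi^2-\eta^2)-\xi-\eta$. The right side is the integral over $\xi,\eta>0$ of
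$$\frac{e^\Psi}{pq}\Bigl(2\xi\eta-\frac{\xi+\eta}{pq}\Bigr)=-(\partial_\xi+\partial_\eta)\,\frac{\xi\eta\,e^\Psi}{pq\,(1-it(\xi-\eta))}.$$
This integral vanishes, because $\xi\eta=0$ on the boundary. Hence $u$ solves~\eqref{eqn:BO}.

It remains to prove that
\begin{equation}\label{eqn:Zbounds}
|Z_x|\lesssim(1+|x|+|t|)^{-3/2},\qquad|Z|\gtrsim(1+|x|+|t|)^{-1}.
\end{equation}
These bounds give the stated decay, and Corollary~\ref{cor:flow}(a) then identifies $u$ with the $H^1$ solution. Since $Z(-x,-t)=\overline{Z(x,t)}$, we may take $t\geq0$. Put $\tau=1+t$.

\subsubsection{The upper bound and the far field}
The functions $Z$ and $Z_x$ are oscillatory integrals with phase $t\xi^2+x\xi$ and amplitudes $b_0=e^{-\xi}/p$ and $b_1=i\xi e^{-\xi}/p$. Using $(\xi/p)'=p^{-2}$, we find that on $(0,\infty)$
$$\|b_0\|_{W^{2,1}}\lesssim\tau,\qquad\|b_1\|_{W^{2,1}}\lesssim1,\qquad\|b_1\|_{W^{1,1}}\lesssim\tau^{-1},$$
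and that $|b_0|+|b_1|+|b_1'|\lesssim\tau^{-1}e^{-\xi/2}$ for $\xi\geq1$. By van der Corput's lemma, an integral with amplitude $b$ is $O(\tau^{-1/2}\|b\|_{W^{1,1}})$. In particular $|Z_x|\lesssim\tau^{-3/2}$.

For $|x|\geq8\tau$, put $\xi_1=|x|/(8\tau)$ and split each integral smoothly into the regions $\xi\leq2\xi_1$ and $\xi\geq\xi_1$. In the first region $|x+2t\xi|\geq|x|/2$, and we integrate by parts twice, using $b_0(0)=1$ and $b_1(0)=0$. The second region contributes $O(\tau^{-1}e^{-\xi_1/2})$ to $Z$ and $O(\tau^{-3/2}e^{-\xi_1/2})$ to $Z_x$. Thus
$$Z=\frac ix+O(\tau x^{-2}),\qquad Z_x=O(|x|^{-3/2}).$$
This proves the first bound in~\eqref{eqn:Zbounds} everywhere. It proves the second for $|x|\geq C_1\tau$, with $C_1$ a large constant.

\subsubsection{The lower bound for $|x|\leq C_1\tau$}
Since $Z$ is continuous and has no zeros, we may assume that $t$ is large. Rotating the contour gives
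$$J=\frac{\sqrt\pi\,e^{i\pi/4}}{2\sqrt t}\,W(\zeta),\qquad W(\zeta)=\frac2{\sqrt\pi}\int_0^\infty e^{-r^2+2i\zeta r}\,dr,\qquad\zeta=\frac{e^{i\pi/4}(x+i)}{2\sqrt t}.$$
We have $W(\zeta)+W(-\zeta)=2e^{-\zeta^2}$. In the upper half-plane, $\Re W$ is the Poisson integral of a Gaussian.

If $x\geq0$, then $\pi/4\leq\arg\zeta\leq3\pi/4$, so $\Re W(\zeta)\gtrsim(1+|\zeta|)^{-1}$. Hence $\Re(e^{-i\pi/4}J)\gtrsim(\sqrt t+x)^{-1}$. The last identity in~\eqref{eqn:ZJ} then gives $|Z|\gtrsim(t+x)^{-1}$.

If $-C_1\tau\leq x\leq0$, we use $|e^{-\zeta^2}|=e^{x/(2t)}$ and $\Im\zeta=(x+1)/\sqrt{8t}$. From the integral defining $W$, we have $|W(-\zeta)|\leq1+O(t^{-1/2})$ for $x\leq 0$, and $|W(-\zeta)|\lesssim t^{-1/2}$ for $x\leq-t/2$. Therefore
$$|W(\zeta)|\geq\min\bigl(2e^{-1/4}-1,\ 2e^{-C_1}\bigr)-O(t^{-1/2})\gtrsim1.$$
By~\eqref{eqn:ZJ}, $|Z|\geq|J|^2\gtrsim t^{-1}$. This completes the proof of~\eqref{eqn:Zbounds}.\qed

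\end{document}
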